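\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cU}{\mathcal U}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\relint}{\operatorname{relint}}
\newcommand{\intt}{\operatorname{int}}
\newcommand{\newterm}{\textsf}

\begin{document}
\title{Koszulity for Lattice Polytopes with Long Edges}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a lattice polytope of dimension $d$ has a Koszul algebra once all of its edges are longer than a bound depending only on $d$. The bound is $O(d\log^{3/2}d)$, which is optimal up to the logarithmic factor. It improves the known quadratic bounds even for the weaker property of normality. The proof extends the factorization spaces of a monoid from lattice points to real points and follows their homology as the point moves. As an application, we obtain numerical criteria for the Koszul property and for Green's property $N_p$ on projective toric varieties with arbitrary singularities.
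\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In \cite{BGT}, Bruns, Gubeladze and Trung proved that if $Q$ is a lattice polytope of dimension $d$, then the algebra of the dilate $cQ$ is generated in degree one for $c\geq d-1$ and is Koszul for $c\geq d$. Hering, Schenck and Smith \cite{HSS} later showed that it has property $N_p$ for $c\geq d-1+p$.

These theorems ask a line bundle on a toric variety to be divisible. One would prefer to ask only that it be positive, that is, of large degree on every invariant curve. The toric versions of Fujita's conjectures hold in this form \cite{Mu,Pa06}. For a polytope, the condition says that every edge has large lattice length. This leads to the \newterm{long edge problem}: do the properties of large dilates persist for all polytopes whose edges are long in terms of the dimension alone?

For normality, the problem was raised at an Oberwolfach workshop in 2007 \cite{HHM}. Gubeladze \cite{Gu} solved that case with the bound $4d(d+1)$, which Haase and Hofmann \cite{HH} lowered to $2d(d+1)$. Koszulity is known for special families, such as polytopes cut out by classical root systems \cite{Pa09}. To our knowledge, no bound on the edges was known to imply it in general. We give one. Set
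\[
\ell(d)=\min\bigl\{(d+1)^2,\ 20\,d\,(\log_2 2d)^{3/2}\bigr\}.
\]

\begin{thm}\label{thm: intro Koszul}
Let $P$ be a lattice polytope of dimension $d\geq1$ whose edges all have lattice length at least $\ell(d)$. Then the algebra
\[
k[P]=\bigoplus_{n\geq0}k\{nP\cap\Z^d\}
\]
is Koszul over every field $k$. In particular, $P$ is normal and its toric ideal is generated by quadrics.
\end{thm}

Edges of length $d-2$ do not suffice even for normality (Example \ref{ex: lower bound}). So the best possible bound is $d^{1+o(1)}$, both for normality and for Koszulity. The same method controls syzygies.

\begin{thm}\label{thm: intro Np}
Let $P$ be a lattice polytope of dimension $d\geq 1$ and let $p\geq0$. If all edges of $P$ have lattice length at least $(p+1)\ell(d)$, then $k[P]$ has property $N_p$.
\end{thm}

For simplices the logarithm can be removed.

\begin{thm}\label{thm: intro simplex}
If $P$ is a simplex, Theorems \ref{thm: intro Koszul} and \ref{thm: intro Np} hold with $3d+3$ in place of $\ell(d)$.
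\end{thm}

We do not decide whether the exact constants known for dilates remain valid for long edges.

Our starting point is the work of Favero and Layeghi \cite{FL}. They attach a factorization space to each morphism of a graded category, and they show that Koszulity amounts to these spaces being bouquets. For affine monoids this description goes back to \cite{LS,PRS}. We prove the bouquet property by letting the element being factored move through the real cone over $P$. The space changes only when the element crosses a wall, and each change is measured by a similar space attached to a face of $P$. Long edges guarantee that, after a short move, every cycle below the top dimension is coned off by a lattice point.

Several ingredients have antecedents. The use of real dilates together with an induction on faces is Gubeladze's idea \cite{Gu}, and the homological degree zero case of our vanishing theorem is a form of his convex normality. The walls we cross are those of the Bondal--Thomsen stratification discussed in \cite{FL}, whose strata index the conic modules of \cite{BG}. The passage from a covering threshold to property $N_p$ parallels Caucci's theorem for abelian varieties \cite{Ca}.

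Section \ref{sec: spaces} introduces factorization complexes of real points. Section \ref{sec: criterion} proves a vanishing theorem for them, assuming a piece of convex-geometric data which we call a rounding system. Section \ref{sec: edges} builds rounding systems from long edges. Section \ref{sec: applications} deduces the theorems above and translates them to toric varieties.

\subsection{Notation and conventions}
\begin{itemize}
\item All homology has coefficients in a fixed field $k$.
\item We place $P$ in $\R^d\times\{1\}$ and write $\Lambda=\Z^{d+1}$, $C=\R_{\geq0}P$ and $M=C\cap\Lambda$. Thus $k[P]$ is the monoid algebra of $M$.
\item The \newterm{degree} $|y|$ of $y\in\R^{d+1}$ is its last coordinate.
\item We write $y\leq y'$ when $y'-y\in C$.
\item For a face $G$ of $P$, we put $C_G=\R_{\geq0}G$ and let $L_G$ be its linear span. The empty set counts as a face, with $C_\emptyset=\{0\}$. If a sum of elements of $C$ lies in $C_G$, then so does each summand.
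\item An edge $e$ has endpoints $v_e,v_e'$. We write $v_e'-v_e=\ell_eu_e$ with $u_e\in\Lambda$ primitive and $\ell_e>0$, and call $\ell_e$ its \newterm{lattice length}. We put $\ell=\min_e\ell_e$.
\item A set of edges is \newterm{independent} if the vectors $u_e$ are linearly independent.
\item $P$ is \newterm{normal} if $M$ is generated in degree one.
\end{itemize}

\section{Factorization Spaces of Real Points}\label{sec: spaces}

We first recall the topological criterion for Koszulity. We then place the spaces occurring in it into a family indexed by $\R^{d+1}$.

\subsection{The topological criterion}

Regard $M$ as a graded category with one object. The \newterm{factorization space} $BM(x)$ of $x\in M\setminus\{0\}$ has a $j$-simplex for each ordered expression of $x$ as a sum of $j+2$ nonzero elements of $M$. Taking partial sums identifies it with the order complex of $\{a\in M:0<a<x\}$. Its dimension is at most $|x|-2$. We use the convention $\widetilde H_{-1}(\emptyset)=k$.

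\begin{thm}[\cite{FL}; see also \cite{LS,PRS}]\label{thm: FL}
For $n\geq1$,
\[
\Ext^i_{k[P]}(k,k)_{-n}\cong\bigoplus_{x\in M,\ |x|=n}\widetilde H^{i-2}(BM(x)).
\]
Hence $k[P]$ is Koszul if and only if $\widetilde H_{i-2}(BM(x))=0$ whenever $|x|\geq i+1$.
\end{thm}

\subsection{Factorization complexes}

For a finite down-closed subset $X\subseteq M$, let $K[X]$ be the chain complex whose basis in degree $i\geq0$ consists of the chains
\[
0=a_0<a_1<\dots<a_i\quad\text{in }X.
\]
The differential is the alternating sum of the omissions of $a_1,\dots,a_i$.

More generally, let $X$ be the difference of two nested finite down-closed sets, and define $K[X]$ as the quotient of their complexes. Its basis consists of the chains in $M$ which start at $0$ and end in $X$, and it depends only on $X$. If $X'$ is down-closed in $X$, there is an exact sequence
\begin{equation}\label{eq: ses}
0\to K[X']\to K[X]\to K[X\setminus X']\to0.
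\end{equation}

\begin{df}
For $y\in\R^{d+1}$ and a face $G$ of $P$, set
\[
D_G(y)=M\cap(y-C_G),\qquad H_i^G(y)=H_i(K[D_G(y)]).
\]
We call $K[D_G(y)]$ the \newterm{factorization complex of $y$ along $G$}. When $G=P$ we drop it from the notation.
\end{df}

The set $D(y)$ is finite and down-closed, and so is $D(y)\setminus D_G(y)$. If $y'\in y-C_G$, then
\begin{equation}\label{eq: restriction}
D_G(y')=D_G(y)\cap D(y').
\end{equation}
We therefore have maps $H_i(y')\to H_i(y)$ for all $y'\leq y$, and for $y'\in y-C_G$ a commutative square
\[
\begin{array}{ccc}
H_i(y')&\longrightarrow&H_i(y)\\
\downarrow&&\downarrow\\
H_i^G(y')&\longrightarrow&H_i^G(y).
\end{array}
\]

\begin{ex}\label{ex: lattice points}
Let $x\in\Lambda\setminus\{0\}$. Then $H_i(x)=0$ for all $i$. Indeed, either $D(x)$ is empty, or the poset $D(x)\setminus\{0\}$ has the maximum $x$. If $x\in M$, then $D_\emptyset(x)=\{x\}$ and
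\[
H_i^\emptyset(x)=\widetilde H_{i-2}(BM(x)).
\]
\end{ex}

\begin{ex}\label{ex: H0}
Let $y\in C$. Then $H_0(y)=0$ if and only if some nonzero $a\in M$ satisfies $a\leq y$.
\end{ex}

Small moves of $y$ have a simple effect.

\begin{lemma}\label{lemma: small moves}
Fix $y$ and $G$.
\begin{enumerate}
\item For all sufficiently small $w\in C_G$, we have $D(y+w)=D(y)$ and $D_G(y+w)=D_G(y)$.
\item For all sufficiently small $w\in\relint C_G$, we have
\[
D_G(y-w)=M\cap(y-\relint C_G).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Only finitely many elements of $M$ have degree at most $|y|+1$. The first equality in (1) follows because $C$ is closed, and the second then follows from \eqref{eq: restriction}. Part (2) holds because $\relint C_G$ is open in $L_G$ and contains $w+C_G$.
\end{proof}

\subsection{Gluing over a convex set}

The next lemma is a form of the nerve lemma. It will let us push cycles down to real points of smaller degree.

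\begin{lemma}\label{lemma: gluing}
Let $K$ be a chain complex with a finite homogeneous basis, and let $B$ be a polytope. Suppose that each basis element $\sigma$ is assigned a nonempty polytope $B_\sigma\subseteq B$, with $B_\sigma\subseteq B_\tau$ whenever $\tau$ occurs in $\partial\sigma$. For $b\in B$, let $K^b$ be the subcomplex spanned by the $\sigma$ with $b\in B_\sigma$.

If $H_j(K^b)=0$ for all $j<i$ and all $b$, then $H_i(K)$ is spanned by the images of the groups $H_i(K^b)$.
\end{lemma}

\begin{proof}
Triangulate $B$ so that every $B_\sigma$ is a subcomplex, and consider
\[
T=\bigoplus_\sigma\sigma\otimes C_*(B_\sigma)\subseteq K\otimes C_*(B).
\]
This is a subcomplex. The augmentation $T\to K$ is a quasi-isomorphism because each $B_\sigma$ is contractible.

Filter $T$ by the skeleta of $B$. The resulting spectral sequence has $E^1_{s,j}=\bigoplus_bH_j(K^b)$, where $b$ runs over the barycenters of the $s$-simplices. These groups vanish for $j<i$, so $E^1_{0,i}\to H_i(T)$ is onto.
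\end{proof}

\section{A Criterion for the Bouquet Property}\label{sec: criterion}

This section contains the topological part of the argument. Edge lengths play no role in it.

\subsection{Rounding systems}

Fix real numbers $\mu,\nu>0$.

\begin{df}\label{def: rounds}
An element $\delta\in C$ \newterm{rounds} a nonempty face $G$ if there is $\rho\in[0,\nu]$ with the following property. For every $c\in\Lambda+L_G$ with $|c|+\rho\in\Z$, there is $a\in\Lambda$ with
\[
c\leq a\leq c+\delta,\qquad |a|=|c|+\rho.
\]
\end{df}

If $\delta$ rounds $G$, then so does every $\delta'\geq\delta$.

\begin{df}\label{def: system}
A \newterm{rounding system of type $(\mu,\nu)$} is a chain of convex open subsets of $\R^{d+1}$,
\[
\cU_d\subseteq\cU_{d-1}\subseteq\dots\subseteq\cU_{-1}\subseteq\{\delta\in C:|\delta|<\mu\},
\]
such that:
\begin{enumerate}
\item $0$ lies in the closure of $\cU_d$;
\item for each face $G$ of dimension $g\geq0$ and each $\delta\in\cU_g$, there is $w\in C_G$ such that $\delta+w$ lies in $\cU_{g-1}$ and rounds $G$.
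\end{enumerate}
\end{df}

\subsection{The vanishing theorem}

\begin{thm}\label{thm: vanishing}
Suppose that $P$ has a rounding system of type $(\mu,\nu)$ with $\mu+\nu<1$. Then for every $i\geq0$:
\begin{enumerate}
\item $H_i^G(y)=0$ for all nonempty faces $G$ and all $y\in\R^{d+1}$ with $|y|\geq i+1+\mu$;
\item $H_i^\emptyset(x)=0$ for all $x\in M$ with $|x|\geq i+1$.
\end{enumerate}
In particular, $k[P]$ is Koszul.
\end{thm}

The essential feature of (1) is that the excess $\mu$ does not grow with $i$. We argue by induction on $i$. For the next three lemmas, fix $i$ and assume that (1) holds in all smaller homological degrees. Thus
\begin{equation}\label{eq: hypothesis}
H_j^G(y)=0\quad\text{for }j<i,\ G\neq\emptyset,\ |y|\geq i+\mu.
\end{equation}
Put $\beta=i+1-\nu$, so that $i+\mu<\beta<i+1$.

\begin{lemma}\label{lemma: onto faces}
If $|y|>i+\mu$, then $H_i(y)\to H_i^G(y)$ is onto for every face $G$, including $G=\emptyset$. Consequently, Theorem \ref{thm: vanishing}(2) holds for $i$.
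\end{lemma}

\begin{proof}
The set $D(y)\setminus D_G(y)$ is the disjoint union of the sets
\[
X_F=M\cap(y-\relint C_F),
\]
where $F$ runs over the faces not contained in $G$. These faces are nonempty. If we list them by decreasing dimension, the partial unions are down-closed.

By Lemma \ref{lemma: small moves}(2), $X_F=D_F(y')$ for some $y'$ with $|y'|>i+\mu$. So $H_{i-1}(K[X_F])=0$ by \eqref{eq: hypothesis}. Repeated use of \eqref{eq: ses} gives $H_{i-1}(K[D(y)\setminus D_G(y)])=0$, and surjectivity follows. For the last assertion, take $G=\emptyset$ and apply Example \ref{ex: lattice points}.
\end{proof}

\begin{lemma}\label{lemma: generation}
Let $G\neq\emptyset$ and $|y|\geq\beta$. Then $H_i^G(y)$ is spanned by the images of the groups $H_i^G(b)$ with $b\in y-C_G$ and $|b|=\beta$.
\end{lemma}

\begin{proof}
Let $X=\{a\in D_G(y):|a|\leq i\}$. Add the remaining points of $D_G(y)$ to $X$ one at a time, in order of degree. A point $a$ contributes the quotient complex $K[\{a\}]$, and $H_i^\emptyset(a)=0$ by Lemma \ref{lemma: onto faces}. Hence $H_i(K[X])\to H_i^G(y)$ is onto.

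Let $B=\{b\in y-C_G:|b|=\beta\}$. For a chain $\sigma$ ending at $a\in X$, put
\[
B_\sigma=\{b\in B:a\leq b\}.
\]
This polytope is nonempty, since it meets the segment from $a$ to $y$. By \eqref{eq: restriction} and the inequality $\beta<i+1$, the subcomplex $K[X]^b$ is exactly $K[D_G(b)]$. Its homology vanishes below degree $i$ by \eqref{eq: hypothesis}. Lemma \ref{lemma: gluing} now applies.
\end{proof}

The third lemma carries out the wall crossing. Fix a point $y^*$ with
\[
i+1+\mu\leq|y^*|<i+2.
\]
For $z\leq y^*$, set
\[
N(z)=\ker\bigl(H_i(z)\to H_i(y^*)\bigr).
\]
If $z'\leq z$, then $N(z')$ maps into $N(z)$.

\begin{lemma}\label{lemma: walls}
Let $G$ be a face of dimension $g\geq0$. Let $z\in\Lambda+L_G$ satisfy $y^*-z\in\cU_g$. Then $N(z)\to H_i^G(z)$ is onto.
\end{lemma}

\begin{proof}
We use induction on $g$.

\smallskip
\emph{Step 1: choice of a segment.} Apply Definition \ref{def: system}(2) to $y^*-z$ to obtain $w\in C_G$. Take small $w_0,w_1\in\relint C_G$ and put
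\[
z_0=z+w_0,\qquad z_1=z-w-w_1,\qquad z_t=(1-t)z_0+tz_1.
\]
Since $\cU_{g-1}$ is open and convex, $y^*-z_t\in\cU_{g-1}$ for all $t\in[0,1]$. In particular,
\begin{equation}\label{eq: degrees}
z_t\leq y^*\quad\text{and}\quad i+1<|z_t|<i+2.
\end{equation}
Moreover, $y^*-z_1$ rounds $G$. By Lemma \ref{lemma: small moves}(1), it suffices to prove the assertion for $z_0$.

The affine space $z+L_G$ contains the finitely many hyperplanes $a+L_F$, where $a\in D_G(z)$ and $F$ is a facet of $G$. Hyperplanes belonging to different facets meet in codimension two. The endpoints $z_0,z_1$ range over open subsets of $z+L_G$, so we may choose them such that the segment avoids all of these intersections.

\smallskip
\emph{Step 2: the map $N(z_1)\to H_i^G(z_1)$ is onto.} By Lemmas \ref{lemma: generation} and \ref{lemma: onto faces}, $H_i^G(z_1)$ is spanned by the images of the groups $H_i(b)$ with $b\in z_1-C_G$ and $|b|=\beta$. It is enough to show that each such $H_i(b)$ maps to zero in $H_i(y^*)$.

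Write $z_1=b+sq$ with $q\in G$. Then $s>\nu$ by \eqref{eq: degrees}. Let $\rho$ be as in Definition \ref{def: rounds} for $\delta=y^*-z_1$, and put $c=b+(\nu-\rho)q$. We have
\[
b\leq c\leq z_1,\qquad c\in\Lambda+L_G,\qquad |c|+\rho=i+1.
\]
So there is $a\in\Lambda$ of degree $i+1$ with
\[
b\leq c\leq a\leq c+\delta\leq y^*.
\]
The map $H_i(b)\to H_i(y^*)$ factors through $H_i(a)$, which is zero by Example \ref{ex: lattice points}.

\smallskip
\emph{Step 3: crossing the walls.} Let $t$ decrease from $1$ to $0$. The finite set $D_G(z_t)$ grows. Surjectivity of $N(z_t)\to H_i^G(z_t)$ persists as long as this set is constant.

Since $z_0-z_1\in\relint C_G$, Lemma \ref{lemma: small moves} describes the jumps. A jump occurs at $t$ when $M$ meets the relative boundary of $z_t-C_G$. By the choice in Step 1, only one facet $F$ of $G$ is involved. Thus, for $t'$ slightly larger than $t$,
\[
D_G(z_t)\setminus D_G(z_{t'})=D_F(z_t)\neq\emptyset.
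\]
In particular $z_t\in\Lambda+L_F$. If $g=0$, then $F=\emptyset$ and $z_t\in\Lambda$, which contradicts \eqref{eq: degrees}. So there are no jumps in that case.

If $g>0$, then \eqref{eq: ses} gives an exact sequence
\[
H_i^G(z_{t'})\to H_i^G(z_t)\to H_i^F(z_t).
\]
We already know that $N(z_{t'})$ maps onto the left term. The induction hypothesis applies to $F$ and $z_t$, so $N(z_t)$ maps onto the right term. Hence $N(z_t)$ maps onto the middle term. After finitely many jumps we reach $t=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: vanishing}]
Part (2) for $i$ is in Lemma \ref{lemma: onto faces}. We prove (1) for $i$.

Suppose first that $|y|=i+1+\mu$. Choose $\delta\in\cU_d$ so small that $y^*=y+\delta$ satisfies $|y^*|<i+2$ and $D(y^*)=D(y)$. Then $N(y)=0$. Lemma \ref{lemma: walls} with $G=P$ and $z=y$ gives $H_i(y)=0$.

Now let $|y|>i+1+\mu$. By Lemma \ref{lemma: generation}, $H_i(y)$ is spanned by images of groups $H_i(b)$ with $b\leq y$ and $|b|=\beta$. The segment from $b$ to $y$ contains a point $y'$ of degree $i+1+\mu$. So each of these maps factors through a group $H_i(y')=0$.

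This proves (1) for $G=P$. Lemma \ref{lemma: onto faces} gives it for the other faces, which completes the induction. Koszulity follows from (2), Example \ref{ex: lattice points} and Theorem \ref{thm: FL}.
\end{proof}

\section{Rounding Systems from Long Edges}\label{sec: edges}

We now look for rounding systems with $\mu+\nu$ as small as possible. A direct construction gives a quadratic bound. A second construction reuses the progress made on larger faces and gives a nearly linear one.

\subsection{Rounding with edges}

\begin{lemma}\label{lemma: zonotope rounds}
Let $v$ be a vertex of a face $G$. Let $E$ be a set of edges of $P$, and let $W$ be the span of the vectors $u_e$ with $e\in E$. Assume that $G$ and all edges in $E$ lie in $v+W$. Let $t_e\geq0$ satisfy $\sum_{e\in E}t_e\leq\nu$ and
\[
(\Lambda\cap W)+\sum_{e\in E}\frac{\ell t_e}{2}[-u_e,u_e]=W.
\]
Then $\delta=\sum_{e\in E}t_e(v_e+v_e')$ rounds $G$.
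\end{lemma}

\begin{proof}
Put $\rho=\sum t_e$ and $Y=\sum t_e[v_e,v_e']$. Every $z\in Y$ has degree $\rho$ and satisfies $0\leq z\leq\delta$. The zonotope $Y$ lies in $\rho v+W$ and contains a translate of the zonotope in the hypothesis. Hence
\[
Y+(\Lambda\cap W)=\rho v+W.
\]
Let $c=\lambda+h$ with $\lambda\in\Lambda$ and $h\in L_G$, and suppose that $n=|h|+\rho$ is an integer. Then $nv-h\in\rho v+W$, so $nv-h=z+\lambda'$ with $z\in Y$ and $\lambda'\in\Lambda$. The point $a=c+z=\lambda+nv-\lambda'$ has the required properties.
\end{proof}

\begin{ex}\label{ex: basis}
Let $G$ have dimension $g$ with $g/\ell\leq\nu$, and let $E$ consist of $g$ independent edges of $G$. The parallelepiped spanned by the $u_e$ tiles $W$ by lattice translates. Taking $t_e=1/\ell$, we see that
\[
w_E=\frac1\ell\sum_{e\in E}(v_e+v_e')\in C_G
\]
rounds $G$. Its degree is $2g/\ell$.
\end{ex}

\begin{prop}\label{prop: elementary}
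The polytope $P$ has a rounding system with $\mu+\nu<(d+1)^2/\ell$. If $P$ is a simplex, it has one with $\mu+\nu<(3d+3)/\ell$.
\end{prop}

\begin{proof}
In both cases take $\nu=d/\ell$. For the first assertion, put $\mu=(d(d+1)+\frac12)/\ell$ and
\[
\cU_g=\{\delta\in\intt C:|\delta|<\mu-g(g+1)/\ell\}.
\]
Adding the element $w_E$ of Example \ref{ex: basis} carries $\cU_g$ into $\cU_{g-1}$, as required.

If $P$ is a simplex, each $\delta\in\R^{d+1}$ is uniquely a combination $\sum_v\delta_vv$ of the vertices. Put $\mu=(2d+\frac52)/\ell$, and let every $\cU_g$ be the box
\[
\{\delta:0<\delta_v<\mu/(d+1)\text{ for all }v\}.
\]
Note that $\mu/(d+1)>2/\ell$. Given $G$ and $\delta$ in the box, let
\[
w=\sum_{v\in G}\max\{0,\,2/\ell-\delta_v\}\,v,
\]
summed over the vertices of $G$. Then $\delta+w$ stays in the box. Also $\delta+w\geq w_E$, where $E$ is a path through all vertices of $G$. So $\delta+w$ rounds $G$.
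\end{proof}

\subsection{Covering by zonotopes}

For the second construction we replace a single basis of edges by an average of bases. We show that this costs only a logarithmic factor. The proof combines Lewis's position \cite{Le} with a randomized form of Babai's nearest plane rounding \cite{Ba}. For covering estimates of this kind for general convex bodies, see \cite{RR}.

\begin{lemma}\label{lemma: covering}
Let $\Gamma$ be a lattice of full rank in a real vector space $W$ of dimension $r<2^m$. Let $N\geq1$, and let $u_1,\dots,u_N\in\Gamma$ and $x_1,\dots,x_N\geq0$ satisfy
\begin{equation}\label{eq: spanning}
\sum_{e:\,u_e\notin U}x_e\geq r-\dim U\quad\text{for every subspace }U\subseteq W.
\end{equation}
Put $Z=\sum_ex_e[-u_e,u_e]$ and $\theta=\sqrt{2\ln2N}$. Then $\Gamma+m\theta Z=W$.
\end{lemma}

\begin{proof}
We use induction on $m$. There is nothing to prove if $r=0$, so let $r>0$. We ignore the indices with $x_e=0$ or $u_e=0$. The remaining $u_e$ span $W$ by \eqref{eq: spanning}.

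Choose a Euclidean norm on $W$. The function $T\mapsto\sum x_e\|Tu_e\|$ is a norm on $\operatorname{End}(W)$, so it attains a minimum on $\operatorname{SL}(W)$. Differentiating at the minimum shows that $\sum x_e(Tu_e)(Tu_e)^{\mathsf T}/\|Tu_e\|$ is a positive multiple of the identity. After changing and rescaling the norm, we may therefore assume that
\[
z=\sum_ex_e\langle z,\hat u_e\rangle u_e\quad\text{for all }z\in W,\qquad\text{where }\hat u_e=u_e/\|u_e\|.
\]
This identity and its trace give
\begin{equation}\label{eq: Lewis}
z\in\Bigl(\max_e|\langle z,\hat u_e\rangle|\Bigr)Z,\qquad\sum_ex_e\|u_e\|=r.
\end{equation}
Let $U$ be the span of the $u_e$ with $\|u_e\|\leq2$. By \eqref{eq: spanning} and \eqref{eq: Lewis}, we have $r-\dim U\leq r/2$.

We claim that $U\subseteq\Gamma+\theta Z$. Choose a basis $b_1,\dots,b_s$ of $U$ among the $u_e$ of norm at most $2$. Its Gram--Schmidt vectors $b_1^*,\dots,b_s^*$ are orthogonal and also have norm at most $2$.

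Start from $p\in U$ and perform the following step for $j=s,\dots,1$. Let $c_j$ be the coefficient of $b_j^*$ in the current vector. Choose $n_j\in\{\lfloor c_j\rfloor,\lfloor c_j\rfloor+1\}$ at random with mean $c_j$, and subtract $n_jb_j$. The final vector is
\[
z=\sum_j(c_j-n_j)b_j^*\in p+\Gamma.
\]
Given the earlier choices, $\xi=c_j-n_j$ has mean zero and lies in an interval of length one. So $\mathbb E\exp(t\xi)\leq\exp(t^2/8)$ by Hoeffding's lemma \cite{Ho}. Applying this successively gives, for all real $t$,
\[
\mathbb E\exp(t\langle z,\hat u_e\rangle)\leq\exp\Bigl(\frac{t^2}{8}\sum_j\langle b_j^*,\hat u_e\rangle^2\Bigr)\leq\exp(t^2/2).
\]
Take $t=\pm\theta$ and sum over $e$. We obtain
\[
\mathbb E\exp\Bigl(\theta\max_e|\langle z,\hat u_e\rangle|\Bigr)\leq2N\exp(\theta^2/2)=\exp(\theta^2).
\]
Hence some outcome has $\max_e|\langle z,\hat u_e\rangle|\leq\theta$. It lies in $\theta Z$ by \eqref{eq: Lewis}, which proves the claim.

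The image of $\Gamma$ in $W/U$ is a lattice, the images of the $u_e$ satisfy \eqref{eq: spanning}, and $\dim W/U<2^{m-1}$. By induction,
\[
W=\Gamma+(m-1)\theta Z+U\subseteq\Gamma+m\theta Z.\qedhere
\]
\end{proof}

\subsection{A nearly linear bound}

Put
\[
\gamma=(\log_22d)\sqrt{2\ln(2d(d+1))},\qquad\kappa=2\gamma/\ell,\qquad\nu=d\kappa.
\]
For an independent set $I$ of edges, possibly empty, let
\[
s_I=\kappa\sum_{e\in I}(v_e+v_e').
\]
Let $\Sigma$ be the convex hull of all the $s_I$, and define
\[
V(\delta)=\max\{|s|:s\in\Sigma,\ s\leq\delta\}\qquad(\delta\in C).
\]
The function $V$ is concave and takes values in $[0,2d\kappa]$. It serves as a potential for the whole descent through a flag of faces.

\begin{lemma}\label{lemma: potential}
For every $\delta\in C$ and every nonempty face $G$, there is $w\in C_G$ such that $\delta+w$ rounds $G$ and
\[
|w|\leq2V(\delta+w)-2V(\delta).
\]
\end{lemma}

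\begin{proof}
Consider the linear program
\[
\text{maximize }2|s|-|w|\quad\text{over }(s,w)\in\Sigma\times C_G\text{ with }s\leq\delta+w.
\]
It is feasible and bounded. Let $(s,w)$ be optimal. Comparison with the feasible points having $w=0$ gives the stated inequality. It remains to show that $\delta+w$ rounds $G$.

By linear programming duality, there is a linear functional $\phi$, nonnegative on $C$, such that $(s,w)$ maximizes
\[
2|s|-|w|+\phi(\delta+w-s)
\]
over all of $\Sigma\times C_G$. Since $C_G$ is a cone, this forces $\phi\leq1$ on $G$. It also shows that $s$ is a convex combination of points $s_I$ for which $I$ maximizes
\begin{equation}\label{eq: weight}
\sum_{e\in I}\bigl(4-\phi(v_e)-\phi(v_e')\bigr).
\end{equation}
Call an edge \newterm{cheap} if $\phi(v_e)+\phi(v_e')<4$. Let $W$ be the span of the directions of the cheap edges, and let $r=\dim W$.

We claim that $G$ and all cheap edges lie in one translate of $W$. Every vertex of $P$ can be joined to the face minimizing $\phi$ by an edge path along which $\phi$ decreases. The graph of that face is connected. So any two vertices with $\phi<2$ are joined by a path of cheap edges. Every vertex of $G$ has $\phi<2$, and so does at least one endpoint of each cheap edge. This proves the claim.

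Suppose that $I$ maximizes \eqref{eq: weight}. Its subset $I^+$ of cheap edges does so as well. Thus no cheap edge can be added to $I^+$ while keeping it independent, so the directions of $I^+$ form a basis of $W$. Since $s_{I^+}\leq s_I$, there is a convex combination $s^+$ of the points $s_{I^+}$ with
\[
s^+\leq s\leq\delta+w.
\]
These points all have the same degree. By Carath\'eodory's theorem, at most $d+1$ of them are needed. Hence
\[
s^+=\kappa\sum_{e\text{ cheap}}x_e(v_e+v_e'),
\]
where $x$ is a convex combination of the indicator vectors of at most $d+1$ bases of $W$.

The vector $x$ has at most $d(d+1)$ nonzero entries, and $\sum x_e=r$. It satisfies \eqref{eq: spanning}, because each basis does. Lemma \ref{lemma: covering} with $m=\lfloor\log_22d\rfloor$ gives
\[
(\Lambda\cap W)+\gamma\sum_ex_e[-u_e,u_e]=W.
\]
(This is trivial if $r=0$.) As $\ell\kappa/2=\gamma$ and $r\kappa\leq\nu$, Lemma \ref{lemma: zonotope rounds} applies with $t_e=\kappa x_e$. So $s^+$ rounds $G$, and therefore $\delta+w$ does too.
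\end{proof}

\begin{prop}\label{prop: nearly linear}
The polytope $P$ has a rounding system with
\[
\mu+\nu<20\,d\,(\log_22d)^{3/2}/\ell.
\]
\end{prop}

\begin{proof}
Let every $\cU_g$ be the set
\[
\cU=\{\delta\in\intt C:|\delta|<2V(\delta)+\kappa\}.
\]
Since $V$ is concave, and hence continuous on $\intt C$, this set is convex and open. Its closure contains $0$, and its elements have degree less than $\mu=(4d+1)\kappa$. If $\delta\in\cU$ and $w$ is given by Lemma \ref{lemma: potential}, then
\[
|\delta+w|<2V(\delta)+\kappa+|w|\leq2V(\delta+w)+\kappa.
\]
So $\delta+w\in\cU$, and we have a rounding system. Finally, $2d(d+1)\leq(2d)^2$ gives
\[
\ell(\mu+\nu)=2(5d+1)\gamma\leq12\sqrt{4\ln2}\;d\,(\log_22d)^{3/2},
\]
and $12\sqrt{4\ln2}<20$.
\end{proof}

\section{Applications to Polytopes and Toric Varieties}\label{sec: applications}

\subsection{Koszulity}

\begin{proof}[Proof of Theorem \ref{thm: intro Koszul}]
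Propositions \ref{prop: elementary} and \ref{prop: nearly linear} provide a rounding system with $\mu+\nu<\ell(d)/\ell\leq1$. Theorem \ref{thm: vanishing} shows that $k[P]$ is Koszul. A Koszul algebra is generated in degree one and has quadratic relations, which gives the remaining assertions.
\end{proof}

The following standard example (see \cite{EW}) shows that the bound must grow at least linearly.

\begin{ex}\label{ex: lower bound}
Let $d\geq3$, and let $Q\subset\R^d$ be the simplex with vertices
\[
0,\ e_1,\ \dots,\ e_{d-1},\ (1,\dots,1,d-1).
\]
A lattice point of $cQ$ with last coordinate $1$ has all coordinates at least $1$. Summing its coefficients with respect to the nonzero vertices gives $c\geq d-2+\frac1{d-1}$. So $(d-2)Q$ contains no such point, while $2(d-2)Q$ contains $(1,\dots,1)$. Hence $(d-2)Q$ is not normal, although all of its edges have lattice length $d-2$.
\end{ex}

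\subsection{Higher syzygies}

Let $A=P\cap\Lambda$, and let $S$ be the polynomial ring with one variable for each element of $A$. The algebra $k[P]$ has \newterm{property $N_p$} if
\[
\Tor_i^S(k[P],k)_n=0\quad\text{for }0\leq i\leq p\text{ and }n\geq i+2.
\]
These groups are computed by the squarefree divisor complexes of \cite{BH}, which also make sense at real points.

\begin{prop}\label{prop: syzygies}
Suppose that for every $y\in C$ with $|y|\geq1+\mu$ there is $a\in A$ with $a\leq y$. Then
\[
\Tor_i^S(k[P],k)_n=0\quad\text{for }n\geq(i+1)(1+\mu).
\]
\end{prop}

\begin{proof}
Give the exterior algebra on $A$ the differential sending each generator to $1$. For $y\in\R^{d+1}$, let $E(y)$ be the subcomplex spanned by the products $a_1\wedge\dots\wedge a_j$ with $a_1+\dots+a_j\leq y$. For $y\in\Lambda$, this is the multidegree $y$ part of the Koszul complex of $k[P]$ over $S$. For $a\in A$, the inclusion $E(y-a)\to E(y)$ is null-homotopic, with homotopy $a\wedge-$.

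We show by induction on $i$ that $H_i(E(y))=0$ whenever $|y|\geq(i+1)(1+\mu)$. Let $K$ be the part of $E(y)$ in homological degrees at most $i$. Put
\[
B=\{b\leq y:|b|=i(1+\mu)\}.
\]
To a basis element $a_1\wedge\dots\wedge a_j$ of $K$, assign the polytope of those $b\in B$ with $a_1+\dots+a_j\leq b$. It is nonempty since $j\leq i$.

The complex $K^b$ is the part of $E(b)$ in degrees at most $i$. By induction, it has no homology below degree $i$. Lemma \ref{lemma: gluing} shows that $H_i(E(y))$ is spanned by the images of the groups $H_i(E(b))$ with $b\in B$.

For such $b$ we have $|y-b|\geq1+\mu$, so $b\leq y-a$ for some $a\in A$. Hence $E(b)\to E(y)$ factors through $E(y-a)$ and is zero on homology.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm: intro Np} and \ref{thm: intro simplex}]
Under the hypothesis of Theorem \ref{thm: intro Np}, there is a rounding system with $\mu+\nu<1/(p+1)$. By Theorem \ref{thm: vanishing}(1) with $i=0$ and Example \ref{ex: H0}, each $y\in C$ of degree at least $1+\mu$ lies above a nonzero element of $M$. Since $P$ is normal, it lies above an element of $A$.

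So Proposition \ref{prop: syzygies} applies. For $i\leq p$ we have $(i+1)(1+\mu)<i+2$, which gives property $N_p$.

For a simplex, use the second rounding system of Proposition \ref{prop: elementary} in this proof and in that of Theorem \ref{thm: intro Koszul}.
\end{proof}

\subsection{Line bundles on toric varieties}

\begin{cor}\label{cor: toric}
Let $X$ be a normal projective toric variety of dimension $d\geq1$ over $k$, and let $\mathcal L$ be a line bundle on $X$. Suppose that $\mathcal L$ has degree at least $\ell(d)$ on every torus-invariant curve. Then $\mathcal L$ is very ample and the section ring
\[
\bigoplus_{n\geq0}H^0(X,\mathcal L^{\otimes n})
\]
is Koszul. If all of these degrees are at least $(p+1)\ell(d)$, then $\mathcal L$ has property $N_p$.
\end{cor}

\begin{proof}
By the toric Kleiman criterion, $\mathcal L$ is ample. Its section ring is $k[P]$ for a lattice $d$-polytope $P$ whose edge lengths are the degrees of $\mathcal L$ on the invariant curves \cite[Chapter 6]{CLS}. Now apply Theorems \ref{thm: intro Koszul} and \ref{thm: intro Np}. An ample line bundle whose section ring is generated in degree one is very ample.
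\end{proof}

The hypothesis can hold for a generator of the Picard group, where theorems about dilates give no information.

\begin{ex}
Let $q_0,\dots,q_d\geq2$ be pairwise coprime, with product $q$. The ample generator of the Picard group of $\mathbb P(q_0,\dots,q_d)$ is $\mathcal O(q)$. Its polytope is a simplex whose edges have lattice lengths $q/(q_iq_j)$. These lengths have no common factor, so the simplex is not a proper dilate of a lattice polytope.

Each length is at least the product of the first $d-1$ primes, which exceeds $3d+3$ when $d\geq4$. By Theorem \ref{thm: intro simplex}, the section ring of $\mathcal O(q)$ is Koszul for all $d\geq4$.
\end{ex}

\begin{thebibliography}{HHM07}

\bibitem[Bab86]{Ba} L. Babai, \emph{On Lov\'asz' lattice reduction and the nearest lattice point problem}, Combinatorica 6 (1986), 1--13.

\bibitem[BG03]{BG} W. Bruns and J. Gubeladze, \emph{Divisorial linear algebra of normal semigroup rings}, Algebr. Represent. Theory 6 (2003), 139--168.

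\bibitem[BGT97]{BGT} W. Bruns, J. Gubeladze and N. V. Trung, \emph{Normal polytopes, triangulations, and Koszul algebras}, J. Reine Angew. Math. 485 (1997), 123--160.

\bibitem[BH97]{BH} W. Bruns and J. Herzog, \emph{Semigroup rings and simplicial complexes}, J. Pure Appl. Algebra 122 (1997), 185--208.

\bibitem[Cau20]{Ca} F. Caucci, \emph{The basepoint-freeness threshold and syzygies of abelian varieties}, Algebra Number Theory 14 (2020), 947--960.

\bibitem[CLS11]{CLS} D. Cox, J. Little and H. Schenck, \emph{Toric Varieties}, Graduate Studies in Mathematics 124, Amer. Math. Soc., 2011.

\bibitem[EW91]{EW} G. Ewald and U. Wessels, \emph{On the ampleness of invertible sheaves in complete projective toric varieties}, Results Math. 19 (1991), 275--278.

\bibitem[FL24]{FL} D. Favero and P. Layeghi, \emph{Topological Koszulity for category algebras}, arXiv preprint, December 2024.

\bibitem[Gub12]{Gu} J. Gubeladze, \emph{Convex normality of rational polytopes with long edges}, Adv. Math. 230 (2012), 372--389.

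\bibitem[HHM07]{HHM} C. Haase, T. Hibi and D. Maclagan (organizers), \emph{Mini-workshop: Projective normality of smooth toric varieties}, Oberwolfach Report 39/2007.

\bibitem[HH17]{HH} C. Haase and J. Hofmann, \emph{Convex-normal (pairs of) polytopes}, Canad. Math. Bull. 60 (2017), 510--521.

\bibitem[HSS06]{HSS} M. Hering, H. Schenck and G. G. Smith, \emph{Syzygies, multigraded regularity and toric varieties}, Compos. Math. 142 (2006), 1499--1506.

\bibitem[Hoe63]{Ho} W. Hoeffding, \emph{Probability inequalities for sums of bounded random variables}, J. Amer. Statist. Assoc. 58 (1963), 13--30.

\bibitem[LS85]{LS} O. A. Laudal and A. Sletsj{\o}e, \emph{Betti numbers of monoid algebras. Applications to 2-dimensional torus embeddings}, Math. Scand. 56 (1985), 145--162.

\bibitem[Lew78]{Le} D. R. Lewis, \emph{Finite dimensional subspaces of $L_p$}, Studia Math. 63 (1978), 207--212.

\bibitem[Mus02]{Mu} M. Musta\c{t}\u{a}, \emph{Vanishing theorems on toric varieties}, Tohoku Math. J. 54 (2002), 451--470.

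\bibitem[Pay06]{Pa06} S. Payne, \emph{Fujita's very ampleness conjecture for singular toric varieties}, Tohoku Math. J. 58 (2006), 447--459.

\bibitem[Pay09]{Pa09} S. Payne, \emph{Lattice polytopes cut out by root systems and the Koszul property}, Adv. Math. 220 (2009), 926--935.

\bibitem[PRS98]{PRS} I. Peeva, V. Reiner and B. Sturmfels, \emph{How to shell a monoid}, Math. Ann. 310 (1998), 379--393.

\bibitem[RR23]{RR} V. Reis and T. Rothvoss, \emph{The subspace flatness conjecture and faster integer programming}, Proceedings of FOCS 2023.

\end{thebibliography}
\end{document}
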